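\documentclass[11pt]{article}
\usepackage{fullpage,amsthm,amsmath,amssymb,algorithm,algpseudocode,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\tO}{\widetilde O}
\newcommand{\dn}{^{\downarrow}}
\newcommand{\exc}{\mathrm{exc}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}

\begin{document}
\title{Finding a Nash-Williams orientation in near-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A classical theorem of Nash-Williams (1960) says that every $2k$-edge-connected graph has a $k$-arc-connected orientation. For a graph with $n$ vertices and $m$ edges, Bhalgat and Hariharan (SODA'09) find such an orientation in time $\tO(m+nk^4)$, and the other known algorithms take time at least quadratic in $n$. We give a randomized algorithm that runs in time $\tO(m)$ for every $k$. The bound also holds when edges carry integer multiplicities and $m$ counts only distinct edges.

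Our algorithm builds on the method of Apers, Gawrychowski and Lee for finding the KT partition, which computes the common refinement of quadratically many cuts from a near-linear generating set. We use such partitions to round a fractional orientation. The main technical step shows that, once $k$ exceeds a fixed power of $\log n$, two partition computations suffice to round a $1/\mathrm{polylog}(n)$ fraction of the fractional in-degrees with no loss of connectivity.
\end{abstract}

\section{Introduction}

Let $G$ be an undirected graph with $n$ vertices and $m$ edges. An orientation of $G$ is \emph{$k$-arc-connected} if at least $k$ arcs enter every nonempty proper subset of the vertices. For such an orientation to exist, every cut of $G$ must contain at least $2k$ edges. Robbins \cite{Rob39} proved that this condition is sufficient for $k=1$, where depth-first search finds an orientation in linear time. Nash-Williams \cite{NW60} proved that it is sufficient for every $k$. We study how quickly the orientation in his theorem can be found.

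The fastest previous algorithms that we know of follow Lov\'asz's proof of the theorem \cite{Lov79}. They delete edges until some vertex has even degree, split off that vertex while preserving connectivity, and recurse. Gabow \cite{Gab94} obtained time $\tO(m+k^2n^2)$ in this way, and Nagamochi and Ibaraki \cite{NI97} obtained $\tO(mn^2)$.\footnote{The notation $\tO$ hides factors polylogarithmic in $n$. ``With high probability'' means with probability $1-n^{-c}$ for any desired constant $c$.} Bhalgat and Hariharan \cite{BH09} split off a constant fraction of the vertices at once and obtained $\tO(m+nk^4)$, which is near-linear for polylogarithmic $k$. A single vertex can now be split off in near-linear time for every $k$ \cite{CLP22}, but the recursion needs up to $n$ such operations. When $m=\Theta(kn)$ and $k\ge n^{1/3}$, all of these bounds exceed the input size by a factor $\Omega(n)$.

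A second proof, due to Frank \cite{Fra80,Fra82}, is polyhedral. Directing half of every edge each way gives a fractional $k$-arc-connected orientation. The fractional solutions form a submodular flow polytope, which is integral by the theorem of Edmonds and Giles \cite{EG77}. This proof is short, but the resulting algorithms rely on general submodular flow machinery.

\subsection{Our results}

We turn the polyhedral proof into a near-linear time algorithm. We allow an edge $e$ to have a positive integer weight $w(e)$, standing for $w(e)$ parallel copies. An orientation then specifies how many copies point each way. Arithmetic on weights has unit cost.

\begin{theorem}\label{thm:main}
Let $k\ge1$, and let $G$ be a $2k$-edge-connected graph with $m$ edges and positive integer weights. There is a randomized algorithm that runs in time $\tO(m)$ and with high probability outputs a $k$-arc-connected orientation of $G$.
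\end{theorem}

This is optimal up to logarithmic factors, which do not depend on $k$. Our new algorithm covers $k\ge k_0$ for a threshold $k_0=\Theta(\log^{15}n)$. Below the threshold we call the algorithm of \cite{BH09}. Section~\ref{sec:app} gives two applications.
\begin{enumerate}
\item For $k\ge k_0$, the orientation has in- and out-degree differing by at most one at each vertex, and it retains almost half of every local edge connectivity.
\item We can add the fewest edges that make a $k$-arc-connected orientation possible, and find that orientation, in near-linear time.
\end{enumerate}

Our starting point is the algorithm of Apers, Gawrychowski and Lee \cite{AGL21} for the \emph{KT partition}, named after Kawarabayashi and Thorup \cite{KT19}. This is the coarsest partition of the vertices in which no part is split by a non-trivial near-minimum cut. There may be $\Omega(n^2)$ such cuts. Each is described by at most two edges of a tree in Karger's packing \cite{Kar00}. Building on \cite{AL21}, they repeatedly find best partners for all tree edges, and so obtain $\tO(n)$ cuts that generate the same partition. We apply this idea to the tight constraints of the orientation polytope. The resulting partition describes the directions in which a fractional solution can move.

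\subsection{Technical overview}

Write $d(S)$ for the weight of the cut around $S$. Given an orientation, let the \emph{imbalance} $x(v)$ be the out-degree of $v$ minus its in-degree, and let $x(S)=\sum_{v\in S}x(v)$. Exactly $(d(S)-x(S))/2$ arcs enter $S$. Thus we want an integer vector with $x(v)\equiv d(\{v\})\pmod 2$ for all $v$ and
\begin{equation}\label{eq:poly}
x(V)=0,\qquad x(S)\le d(S)-2k\quad\text{for all }\emptyset\ne S\subsetneq V.
\end{equation}
The zero vector satisfies \eqref{eq:poly} but has the wrong parity at the vertices of odd degree. We will change each of these coordinates to $\pm1$.

The constraints that are tight for the current $x$ partition $V$ into \emph{atoms}. Every atom contains an even number of vertices with the wrong parity. We can give any two of them the values $+1$ and $-1$, since every constraint that separates them has slack at least one. This is a form of pipage rounding \cite{AS04,CCPV11}. It may take $n/2$ steps, so we need to treat many pairs at once.

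Different atoms can be treated independently, by a standard product property of base polytopes. Within an atom, we select a $1/\mathrm{polylog}(n)$ fraction of the remaining vertices and pair them so that \emph{every near-minimum cut separates at most two pairs}. The selection uses polylogarithmically many cross-free families, built so that every near-minimum cut is a union of two of their members. Klein, Olver and Yeoh \cite{KOY26} also reduce near-minimum cuts to a laminar family, through the polygon representation, in order to construct thin trees. We need the constant two and a near-linear construction, and we work directly from the tree packing.

One obstacle remains: a constraint with slack one may separate two pairs. To locate these constraints we move by \emph{half} a step, which makes them tight, and compute the atoms again. An Euler tour on the new atoms then tells us which pairs should finish the step and which should move back. The same use of Euler tours is familiar from flow rounding \cite{Coh95}.

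All of this requires that the constraints with small slack come from near-minimum cuts of $G$. We ensure it by reversing the step at random in each atom. A martingale argument then keeps $|x(S)|$ far below $d(S)$ for every $S$. This also lets us recover the orientation from $x$ with an approximate maximum flow.

\section{Preliminaries}

\paragraph{Graph notation}
Fix a $2k$-edge-connected graph $G=(V,E,w)$ with minimum cut weight $\lambda\ge2k$. A \emph{shore} is a set $\emptyset\ne S\subsetneq V$, and $\bar S=V\setminus S$. For disjoint $X,Y$, let $w(X,Y)$ be the weight of the edges between them. The function $d(S)=w(S,\bar S)$ is submodular. We call a shore \emph{low} if $d(S)\le17k/8$, and \emph{high} otherwise.

A set \emph{separates} two vertices if it contains exactly one of them. The \emph{meet} of a family of shores is the partition in which two vertices share a part iff no member of the family separates them. Shores $S,S'$ \emph{cross} if $S\cap S'$, $S\setminus S'$, $S'\setminus S$ and $V\setminus(S\cup S')$ are all nonempty. A family with no crossing pair is \emph{cross-free}. A shore \emph{2-respects} a spanning tree if at most two tree edges leave it. We store such a shore by these edges and one bit for the side.

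\paragraph{Heavy path decomposition}
The edges of a rooted tree can be partitioned in linear time into downward paths, called \emph{heavy paths}, so that every path from the root uses edges of only $O(\log n)$ of them \cite{ST83}.

\paragraph{Algorithmic preliminaries}
We use the following results on cuts.

\begin{theorem}[\cite{KS96,Kar00}; see {\cite[Theorem 24]{AL21}}]\label{thm:karger}
For every integer $\alpha\ge1$, at most $n^{2\alpha}$ cuts have weight at most $\alpha\lambda$. In time $\tO(m)$ one can find $O(\log n)$ spanning trees such that, with high probability, every cut of weight at most $17\lambda/16$ 2-respects one of them.
\end{theorem}

We fix these trees and root each one. Every low shore 2-respects one of them. The side of a 2-respecting cut that avoids the root consists of at most two intervals in the preorder of the tree. Hence, after $\tO(m)$ preprocessing, two-dimensional range sums give its weight in polylogarithmic time \cite{MN20,GMW21}. For a vector $x$, prefix sums likewise give $x(S)$ after $\tO(n)$ preprocessing.

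\begin{lemma}[{\cite[Section 5]{AGL21}}]\label{lem:meet}
The meet of $N\le\mathrm{poly}(n)$ shores, each given as a 2-respecting cut of one of $O(\log n)$ trees, can be computed in time $\tO(n+N)$.
\end{lemma}

A matrix $M$ is \emph{Monge} if $M_{ij}+M_{i'j'}\le M_{ij'}+M_{i'j}$ whenever $i<i'$ and $j<j'$.

\begin{lemma}[\cite{AKMSW87}]\label{lem:smawk}
The first minimum entry of every row and every column of an $a\times b$ Monge matrix can be found with $O(a+b)$ time and entry evaluations.
\end{lemma}

The next two theorems are used only in the analysis.

\begin{theorem}[\cite{Fuj84}]\label{thm:fuj}
Let $b$ be a function on shores that satisfies the submodular inequality for all crossing pairs. Suppose that $B=\{x\in\mathbb R^V:x(V)=0,\ x(S)\le b(S)\text{ for all shores }S\}$ is nonempty. Then $B$ is a base polytope. In particular, $f(S)=\max_{x\in B}x(S)$ is submodular on all subsets of $V$.
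\end{theorem}

\begin{theorem}[\cite{Rac02}]\label{thm:racke}
There are a laminar family $\cR$ of shores and a number $\rho=O(\log^3n)$ such that every $x\in\mathbb R^V$ with $x(V)=0$ satisfies
\[
\max_{S}\frac{|x(S)|}{d(S)}\le\rho\max_{S\in\cR}\frac{|x(S)|}{d(S)}.
\]
\end{theorem}

Finally we need flows, and the known algorithm for small $k$. The \emph{divergence} of a flow at a vertex is its outflow minus its inflow. Its \emph{congestion} is the largest ratio of flow to capacity on an edge.

\begin{theorem}[\cite{Pen16}]\label{thm:peng}
Given a connected undirected graph with polynomially bounded integer capacities and a vector $x$ with $x(V)=0$, one can with high probability find in time $\tO(m)$ a flow of divergence $x$ whose congestion is at most twice the optimum.
\end{theorem}

\begin{lemma}[\cite{ST83}; see \cite{KP15}]\label{lem:flowround}
A flow with integral divergence can be turned in time $\tO(m)$ into an integral flow with the same divergence, by rounding each edge value up or down.
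\end{lemma}

\begin{theorem}[\cite{BH09}]\label{thm:bh}
A $k$-arc-connected orientation of an unweighted $2k$-edge-connected graph can be found in time $\tO(m+nk^4)$.
\end{theorem}

\section{Data structures}\label{sec:ds}

In this section we organize the low shores of $G$ and show how to select pairs of vertices. All structures are built once, before the rounding starts.

\subsection{Grids of cuts}

\begin{definition}[grid]
Let $\emptyset\ne X_1\subset\dots\subset X_a$ and $Y_1\subset\dots\subset Y_b$, where $X_a\cap Y_b=\emptyset$ and $X_a\cup Y_b\ne V$. The shores $S_{ij}=X_i\cup Y_j$ are the \emph{cells} of a \emph{grid} of size $a+b$.
\end{definition}

The intersection of two cells is the cell given by the smaller row index and the smaller column index. Their union is given by the larger indices. So the values of any submodular function on a grid form a Monge matrix. Such matrices on pairs of tree paths were introduced by Mukhopadhyay and Nanongkai \cite{MN20}. The additional feature we need is item (ii) below.

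\begin{lemma}\label{lem:grids}
In time $\tO(m)$ we can find grids of total size $\tO(n)$, divided into $q=O(\log^4n)$ classes, such that with high probability:
\begin{enumerate}
\item[(i)] for every low shore $S$, one of $S,\bar S$ is a cell of some grid;
\item[(ii)] cells of different grids in the same class do not cross;
\item[(iii)] all cells in a class 2-respect the same tree from Theorem~\ref{thm:karger}.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat each tree $T$ separately. The cuts defined by single edges of $T$ become $1\times1$ grids with $Y_1=\emptyset$, and these form one class.

For pairs of edges we split $T$ recursively. A subtree $K$ with at least two edges has a vertex $z$ at which it splits into subtrees $L,R$ that share only $z$ and each have at most two thirds of its edges. We recurse on $L$ and $R$, to depth $O(\log n)$. Any two edges of $T$ are placed in different halves at exactly one split.

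Consider one split. For $e\in E(K)$, let $e\dn$ be the vertex set of the component of $T-e$ that avoids $z$. Edges $e\in L$ and $f\in R$ define the shore $e\dn\cup f\dn$. Root $L$ and $R$ at $z$ and decompose them into heavy paths. Heavy paths $h$ of $L$ and $h'$ of $R$, read from the bottom up, define a grid with cells $e\dn\cup f\dn$ for $e\in h$, $f\in h'$. We keep this grid iff it has a low cell. This gives (i) and (iii).

\emph{Size.} We claim that each heavy path belongs to $O(\log n)$ kept grids. By symmetry, consider a path $h$ of $L$. Suppose that $S_t=e_t\dn\cup f_t\dn$ is low for $t=1,2,3$, where $e_t\in h$ and the sets $f_t\dn$ are pairwise disjoint. Let $Q_0=S_1\cap S_2\cap S_3$, and let $Q_t$ consist of the vertices that lie in $S_t$ and in neither of the other two sets. All four are shores, because the $e_t\dn$ are nested and $f_t\dn\subseteq Q_t$. We use the standard inequality
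\[
d(S_1)+d(S_2)+d(S_3)\ge d(Q_0)+d(Q_1)+d(Q_2)+d(Q_3).
\]
To check it, label each vertex by its membership vector in $\{0,1\}^3$. The $Q_t$ are the four label classes of odd weight. An edge is counted on the left according to the Hamming distance of its labels, and no more often on the right. The inequality gives $51k/8\ge8k$, a contradiction. Hence the edges of $R$ that form a low cell with some edge of $h$ lie on two paths from $z$. These meet $O(\log n)$ heavy paths, which proves the claim. The kept grids of $T$ therefore have total size $O(n\log^2n)$.

\emph{Classes.} Within one split, draw an arc from a kept grid $(h,h')$ to another kept grid $(g,g')$ if the top edge of $g$ is equal to or above the top edge of $h$, or if the same holds for $g'$ and $h'$. There are $O(\log n)$ such paths $g$ and $g'$, so by the claim all out-degrees are $O(\log^2n)$. The underlying graph is thus $O(\log^2n)$-degenerate, and we properly color it greedily with $O(\log^2n)$ colors. Cells of non-adjacent grids are disjoint.

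A class consists of the grids with the same tree, recursion depth and color. It remains to compare cells from different splits at the same depth. Their defining edges lie in opposite halves of an earlier split, say at $z_0$. The sides of the two cuts that avoid $z_0$ then meet no common component of $T-z_0$, so they are disjoint. This proves (ii).

\emph{Time.} Along with $K$ we maintain the graph $G_K$ obtained from $G$ by contracting the tree edges outside $K$ and merging parallel edges. The graph $G_L$ arises from $G_K$ by merging $V(R)$ into $z$, and symmetrically for $G_R$. So $|E(G_L)|+|E(G_R)|\le|E(G_K)|+|E(K)|$, and all these graphs together have $\tO(m)$ edges.

To decide which grids to keep we follow \cite[Section 4.2]{AGL21}. Let $\Lambda(h,h')$ list the edges of $G_K$ with one end below the top edge of $h$ and the other below the top edge of $h'$. An edge is in $O(\log^2n)$ lists, so all nonempty lists can be built in total time $\tO(m)$. We have
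\[
d(e\dn\cup f\dn)=d(e\dn)+d(f\dn)-2w(e\dn,f\dn).
\]
If $\Lambda=\Lambda(h,h')$ is empty, every cell has weight at least $4k$. Otherwise the listed edges divide each of $h,h'$ into at most $|\Lambda|+1$ runs, such that $w(e\dn,f\dn)$ depends only on the runs of $e$ and $f$. From each run we take an edge minimizing $d(e\dn)$, using a range minimum query. The minimum of the grid is attained on these rows and columns, and Lemma~\ref{lem:smawk} finds it in time $\tO(|\Lambda|)$.
\end{proof}

\subsection{A cross-free cover}

\begin{lemma}\label{lem:cover}
Given the grids, in time $\tO(n)$ we can find $2q$ cross-free families, with $\tO(n)$ members in total, such that every member has weight at most $3k$ and, for every low shore $S$, one of $S,\bar S$ is the union of two members. The two members may come from different families.
\end{lemma}

\begin{proof}
Put $\exc(S)=d(S)-2k\ge0$ and $\eta=k/8$, so that $S$ is low iff $\exc(S)\le\eta$. By submodularity, the union and the intersection of two cells of a grid each have excess at most the sum of the two excesses.

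Consider one grid. Using Lemma~\ref{lem:smawk}, delete the rows and columns with no low cell. If any remain, renumber them as $1,\dots,a$ and $1,\dots,b$, and let $S_{i,\mu(i)}$ be a low cell of row $i$. Starting with $j=b$, do the following for $i=a,\dots,1$:
\begin{enumerate}
\item set $j\gets\min\{j,\mu(i)\}$;
\item while $j>1$ and $\exc(S_{i,j-1})\le2\eta$, decrease $j$ by one;
\item set $\pi(i)=j$.
\end{enumerate}
This takes $O(a+b)$ evaluations. Since $\pi$ is nondecreasing, the cells $S_{i,\pi(i)}$ form a chain.

The column $\pi(i)$ was reached in some row $i'\ge i$ with $\exc(S_{i',\pi(i)})\le2\eta$. As $\pi(i)\le\mu(i)$, we have $S_{i,\pi(i)}=S_{i',\pi(i)}\cap S_{i,\mu(i)}$. So this cell has excess at most $3\eta$ and weight at most $3k$.

Next, if $S_{i,j_0}$ is low then $\pi(i)\le j_0$. Suppose not, and let $j=\pi(i)-1$, so that $j_0\le j<\mu(i)$. Column $j$ contains a low cell $S_{i'j}$. If $i'\le i$ then $S_{ij}=S_{i'j}\cup S_{i,j_0}$, and otherwise $S_{ij}=S_{i'j}\cap S_{i,\mu(i)}$. Either way $\exc(S_{ij})\le2\eta$, and step 2 would not have stopped at $\pi(i)$.

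Exchanging rows and columns gives a second chain $S_{\pi'(j),j}$ with the same properties. Every low cell now satisfies
\[
S_{ij}=S_{i,\pi(i)}\cup S_{\pi'(j),j}.
\]
For each class, the first chains of its grids form one family and the second chains form another. Both are cross-free by Lemma~\ref{lem:grids}(ii).
\end{proof}

We store each family as a rooted tree, which we call its \emph{inclusion tree}. First replace every member by the side avoiding the root of its spanning tree. This makes the family laminar and does not change which pairs a member separates. The inclusion tree has the vertices as leaves, the members as internal nodes, and $V$ as root. To build it, process the members by increasing cardinality. Keep one representative vertex of each current maximal set, initially each singleton, in a search tree ordered by preorder. The children of a new member are given by the representatives in its at most two intervals, and we replace these by one of them. The total time is $\tO(n)$.

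\subsection{Selecting pairs}

To control the high shores we use an order derived from a thin spanning tree. Obtaining such trees by sampling is known; see \cite{GHJS09}.

\begin{lemma}\label{lem:order}
For some $\tau=\Theta(\log n)$, in time $\tO(m)$ we can find a linear order on $V$ such that, with high probability, every shore $S$ separates at most $\tau d(S)/k$ pairs of consecutive vertices.
\end{lemma}

\begin{proof}
Let $p=C\ln n/k$ for a large constant $C$. Keep each edge $e$ independently with probability $\min\{1,pw(e)\}$. The cut around $S$ keeps no edge with probability at most $e^{-pd(S)}$. By a Chernoff bound, it keeps more than $6pd(S)$ edges with probability at most $2^{-6pd(S)}$. Grouping the cuts by $2k(\alpha-1)\le d(S)<2k\alpha$ and using Theorem~\ref{thm:karger}, one of these events occurs for some cut with probability at most $\sum_{\alpha\ge2}2n^{2\alpha-2C(\alpha-1)}=O(n^{4-2C})$.

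Otherwise the sample is connected, and we output the preorder of one of its spanning trees. This order shortcuts a walk that uses each tree edge twice. So $\tau=12C\ln n$ suffices.
\end{proof}

From now on we assume that the randomized constructions above have succeeded.

\begin{lemma}\label{lem:pairs}
There is a $\kappa=O(\log^6n)$ with the following property. Let $\cA$ be a partition of $V$, and let $U\subseteq V$ have even intersection with every part. In time $\tO(n)$ we can find a set $P$ of at least $|U|/\kappa$ disjoint pairs in $U$, each inside one part, such that the number $c_A(S)$ of pairs inside $A\in\cA$ separated by a shore $S$ satisfies
\[
c_A(S)\le\tau d(S)/k\quad\text{for all }S,\qquad c_A(S)\le2\quad\text{for low }S.
\]
\end{lemma}

\begin{proof}
List each $U\cap A$ in the order of Lemma~\ref{lem:order}. Pair the first vertex with the second, the third with the fourth, and so on. The pairs of one part span disjoint intervals of the order, so the first bound holds for them and for any subset of them.

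Say that two pairs in the same part \emph{conflict} if some member of a family from Lemma~\ref{lem:cover} separates both. A member separates at most $3\tau$ pairs of any one part. For each part $A$ and each inclusion tree, form the compressed tree on the leaves $U\cap A$ and their lowest common ancestors. It has $O(|U\cap A|)$ nodes and is built in time $\tO(|U\cap A|)$ by sorting and ancestor queries. Every nonempty intersection of a member with $U\cap A$ is the set of leaves below one of these nodes. Each node is a member, a singleton or $V$, and so separates at most $3\tau$ pairs of $A$.

By walking along the path of each pair in the compressed tree, we list the pairs separated by each node, and hence all conflicts. There are $O(q\tau^2|U|)$ conflicts in total, among $|U|/2$ pairs. The minimum-degree greedy algorithm finds a conflict-free set $P$ of size $\Omega(|U|/(q\tau^2))$.

A pair separated by a union of two members is separated by one of them. Each member separates at most one pair of $P$ inside $A$. Lemma~\ref{lem:cover} therefore gives $c_A(S)\le2$ for low $S$.
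\end{proof}

\section{Rounding the imbalances in near-linear time}\label{sec:round}

For a sufficiently large constant $C$, set
\[
N=\lceil C\kappa\ln n\rceil,\qquad k_0=C\rho^2N\tau\ln n,\qquad\gamma=\frac1{40}\sqrt{k_0/k}.
\]
Taking $\rho=\Theta(\log^3n)$ and $\kappa=\Theta(\log^6n)$, we have $k_0=\Theta(\log^{15}n)$. Throughout this section $k\ge k_0$. In particular $\gamma\le1/40$ and $k\ge30\tau$.

For $x\in\mathbb R^V$ and a shore $S$, define the \emph{slack} $\sigma_x(S)=d(S)-2k-x(S)$. We call $x$ \emph{feasible} if it satisfies \eqref{eq:poly}, and \emph{light} if $|x(S)|\le\gamma d(S)$ for all shores $S$. A high shore has $d(S)-2k>d(S)/17$. Since $1/17-1/40>1/30$, we get
\begin{equation}\label{eq:high}
\sigma_x(S)\ge d(S)/30\ge\tau d(S)/k\qquad\text{if $x$ is light and $S$ is high.}
\end{equation}
Our main technical result is the following.

\begin{theorem}\label{thm:round}
If $k\ge k_0$, then in time $\tO(m)$ we can with high probability find a light feasible vector $x$ that is $\pm1$ on the vertices of odd degree and $0$ on the others.
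\end{theorem}

\subsection{Atoms}

\begin{definition}[atoms]
Let $x$ be feasible. A shore $S$ is \emph{tight} for $x$ if $\sigma_x(S)=0$. The \emph{atoms} of $x$ are the parts of the meet of its tight shores.
\end{definition}

The slack is not a symmetric function, so the theorem of \cite{AGL21} does not compute the atoms directly. Its method does apply: best partners of the tree edges give a small generating set.

\begin{lemma}\label{lem:atoms}
Given the grids, the atoms of a light feasible vector $x$ can be computed in time $\tO(n)$.
\end{lemma}

\begin{proof}
For each grid consider the two matrices with entries $d(S_{ij})-2k\mp x(S_{ij})$. They are Monge and nonnegative, and their entries are the slacks of the cells and of their complements. By \eqref{eq:high} every tight shore is low. So by Lemma~\ref{lem:grids}(i) it appears as a zero of one of these matrices.

Use Lemma~\ref{lem:smawk} to collect the first zero, if any, of each row and each column of every matrix. Suppose that $(i,j)$ is a zero, and that $(i,j')$ and $(i',j)$ were collected for its row and column. Then $S_{ij}=S_{ij'}\cup S_{i'j}$, so any two vertices separated by $S_{ij}$ are separated by a collected cell. The $\tO(n)$ collected cells thus have the same meet as all tight shores, and Lemma~\ref{lem:meet} computes it.
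\end{proof}

The next two lemmas are standard consequences of uncrossing. We prove them in the form that we need.

\begin{lemma}\label{lem:parity}
Let $x$ be feasible and let $U\subseteq V$ have even size. If every tight shore contains an even number of vertices of $U$, then so does every atom.
\end{lemma}

\begin{proof}
Call a set even if its intersection with $U$ has even size. By submodularity, if $S,S'$ are tight, $S\cap S'\ne\emptyset$ and $S\cup S'\ne V$, then $S\cap S'$ and $S\cup S'$ are tight.

Fix an atom $A$ and $r\in A$. Let $Z_1,Z_2,\dots$ be the maximal tight shores avoiding $r$. Let $W_1,W_2,\dots$ be the maximal shores that avoid $r$ and have a tight complement. By the closure property, the $Z_i$ are pairwise disjoint, and so are the $W_j$. All these sets are even, and their union is $\bar A$.

Each $Z_i\cap W_j$ is even as well. This is clear if one of the two sets contains the other. Otherwise $Z_i\cap\bar W_j\ne\emptyset$ and $Z_i\cup\bar W_j\ne V$, so $Z_i\setminus W_j$ is tight and hence even, and the claim follows by subtraction from $Z_i$. By inclusion--exclusion $\bar A$ is even, and so is $A$.
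\end{proof}

\begin{lemma}\label{lem:product}
Let $x$ be feasible. For each atom $A$ of $x$, let $y_A$ be a vector supported on $A$ such that $x+y_A$ is feasible. Put $x^*=x+\sum_Ay_A$. Then:
\begin{enumerate}
\item[(i)] $x^*$ is feasible;
\item[(ii)] every atom of $x$ is a union of atoms of $x^*$;
\item[(iii)] if $S$ is tight for $x+y_A$, then $S\cap A$ is a union of atoms of $x^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f(S)$ be the maximum of $z(S)$ over feasible $z$. It is submodular by Theorem~\ref{thm:fuj}, and $f(S)\le d(S)-2k$ for every shore. Call $S\subseteq V$ \emph{saturated} for a feasible $z$ if $z(S)=f(S)$. The saturated sets include $\emptyset$, $V$ and all tight shores, and they are closed under union and intersection. Every saturated set is a union of atoms of $z$. Indeed, moving a sufficiently small amount of value between two vertices of one atom preserves feasibility.

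Take a maximal chain $\emptyset=C_0\subset\dots\subset C_t=V$ of sets saturated for $x$, and put $A_i=C_i\setminus C_{i-1}$. No tight shore $S$ splits $A_i$, since otherwise $C_{i-1}\cup(S\cap C_i)$ could be added to the chain. So the $A_i$ are exactly the atoms of $x$. Write $y_i=y_{A_i}$. As $y_i(A_i)=y_i(V)=0$, we have $y_i(C_j)=0$ for all $i,j$.

For any set $S$, submodularity and the feasibility of $x+y_i$ give
\[
f(S\cap C_i)-f(S\cap C_{i-1})\ \ge\ f\bigl(C_{i-1}\cup(S\cap A_i)\bigr)-f(C_{i-1})\ \ge\ (x+y_i)(S\cap A_i).
\]
Summing over $i$ yields $f(S)\ge x^*(S)$, which proves (i). Every $C_j$ is saturated for $x^*$, which proves (ii).

For (iii), let $S$ be tight for $x+y_i$. The sets $S$, $C_{i-1}$ and $C_i$ are saturated for $x+y_i$, and hence so is $S'=C_{i-1}\cup(S\cap A_i)$. Since $y_j(S')=0$ for $j\ne i$, the set $S'$ is also saturated for $x^*$. Thus $S\cap A_i=S'\setminus C_{i-1}$ is a union of atoms of $x^*$.
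\end{proof}

\subsection{One round}

A \emph{partial solution} is a feasible vector $x\in\{-1,0,1\}^V$ that vanishes on the vertices of even degree. Let $U(x)$ be the set of vertices of odd degree on which it vanishes. A \emph{signing} of a set $P$ of disjoint pairs is a vector that is $+1$ on one vertex of each pair, $-1$ on the other, and $0$ elsewhere. For a vector $y$, we write $y_A$ for the vector that agrees with $y$ on $A$ and is zero elsewhere.

\begin{algorithm}[htbp]
\caption{$\textsc{Round}(x)$}\label{alg:round}
\textbf{Input:} A light partial solution $x$.\\
\textbf{Output:} A partial solution $x''$.
\begin{algorithmic}[1]
\State Compute the set $\cA$ of atoms of $x$.
\State Apply Lemma~\ref{lem:pairs} to $\cA$ and $U(x)$ to obtain $P$.
\State Take any signing $y$ of $P$. For each $A\in\cA$, multiply $y_A$ by an independent uniform sign.
\State Compute the set $\cA'$ of atoms of $x'=x+y/2$.
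\State Find a signing $y'$ of $P$ with $y'(A')=0$ for all $A'\in\cA'$.
\State For each $A\in\cA$, multiply $y'_A$ by an independent uniform sign.
\State Return $x''=x'+y'/2$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:half}
If $x$ is a light partial solution, then steps 1--3 of Algorithm~\ref{alg:round} can be carried out in time $\tO(n)$. Moreover, $x+z/2$ is feasible for every signing $z$ of $P$.
\end{lemma}

\begin{proof}
Modulo $2$, the number $d(S)$ counts the odd-degree vertices in $S$, and $x(S)$ counts those with nonzero value. Hence $\sigma_x(S)\equiv|U(x)\cap S|\pmod2$. The same count for $V$ shows that $|U(x)|$ is even. By Lemma~\ref{lem:parity}, every atom contains an even number of vertices of $U(x)$. Lemmas~\ref{lem:atoms} and~\ref{lem:pairs} now give the first claim.

For the second, by Lemma~\ref{lem:product}(i) it suffices to show $z_A(S)/2\le\sigma_x(S)$ for every atom $A$ and shore $S$. We have $|z_A(S)|\le c_A(S)$, so assume $c_A(S)\ge1$. Then $S$ splits an atom and is not tight. Its slack is an integer, so $\sigma_x(S)\ge1$. If $S$ is low then $c_A(S)\le2$. If $S$ is high then $c_A(S)\le\sigma_x(S)$ by \eqref{eq:high}. The inequality holds in both cases.
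\end{proof}

\begin{lemma}\label{lem:full}
Suppose that $x$ is a light partial solution and that $x'$ is light. Then steps 4--7 can be carried out in time $\tO(n)$, and $x''$ is a partial solution with $U(x'')\subseteq U(x)$. With probability at least $1/2$ over step 6, $|U(x'')|\le(1-1/\kappa)|U(x)|$.
\end{lemma}

\begin{proof}
The vector $x'$ is feasible by Lemma~\ref{lem:half}, so Lemma~\ref{lem:atoms} computes $\cA'$. If $S$ is tight for $x'$, then $y(S)=2\sigma_x(S)$ is even. So $S$ contains an even number of vertices covered by $P$. By Lemma~\ref{lem:parity}, so does every $A'\in\cA'$.

Consider the multigraph with node set $\cA'$ and one edge, possibly a loop, for each pair of $P$. All its degrees are even. Orient it along closed trails, and let $y'$ be $+1$ at the tail and $-1$ at the head of each pair. This implements step 5. By Lemma~\ref{lem:product}(ii), each $A'$ lies inside one atom of $x$. Hence $y'(A')=0$ still holds after step 6.

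We now show that $x''=x+(y+y')/2$ is feasible. By Lemma~\ref{lem:product}(i), it suffices to consider $x+(y_A+y'_A)/2$ for one atom $A\in\cA$. Suppose that this vector violates the constraint of $S$. Then
\[
\sigma_x(S)<\tfrac12\bigl(y_A(S)+y'_A(S)\bigr)\le c_A(S).
\]
As in Lemma~\ref{lem:half}, $S$ must be low, with $\sigma_x(S)\ge1$ and $c_A(S)\le2$. The vector $(y+y')/2$ is integral, so $\sigma_x(S)=1$ and $y_A(S)=y'_A(S)=2$. Thus $S$ is tight for $x+y_A/2$. By Lemma~\ref{lem:product}(iii), applied to the vectors $y_A/2$, the set $S\cap A$ is a union of atoms of $x'$. It follows that $y'_A(S)=y'(S\cap A)=0$, a contradiction.

The vector $x''$ equals $\pm1$ on the pairs where $y$ and $y'$ agree, and equals $x$ elsewhere. So it is a partial solution. Reversing all signs in step 6 exchanges the agreeing and the disagreeing pairs. With probability at least $1/2$, therefore, at least half of the pairs agree. In that case at least $|P|\ge|U(x)|/\kappa$ vertices leave $U(x)$.
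\end{proof}

\subsection{Rounding algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Build the structures of Section~\ref{sec:ds}. Start from the partial solution $0$ and apply \textsc{Round} $N$ times, aborting if a step cannot be carried out within its time bound. The total time is $\tO(m)$.

Let $x_0=0,x_1,\dots,x_{2N}$ be the vectors after each half step, so that each round contributes its $x'$ and its $x''$. For the analysis, freeze the sequence at the first vector that is not light. Until then Lemmas~\ref{lem:half} and~\ref{lem:full} apply. We show that with high probability the sequence is never frozen.

Fix a shore $S$ and a round that starts at $x$. Each half step of this round changes the sum over $S$ by $\sum_{A\in\cA}\xi_Aa_A$. Here the $\xi_A$ are fresh uniform signs, and the $a_A$ are determined before the signs are drawn. By Lemma~\ref{lem:pairs},
\[
|a_A|\le c_A(S)/2\le\tau d(S)/(2k).
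\]
Apply Lemma~\ref{lem:half} to a signing that puts the $+1$ of every separated pair inside $S$. This gives $\sum_Ac_A(S)/2\le\sigma_x(S)\le2d(S)$. Combining the two bounds,
\[
\sum_Aa_A^2\le\tau d(S)^2/k.
\]
Since $\mathbb E\,e^{\theta\xi a}\le e^{\theta^2a^2/2}$ for a uniform sign $\xi$, conditioning on one half step at a time gives $\mathbb E\,e^{\theta x_t(S)}\le\exp(\theta^2N\tau d(S)^2/k)$ for all real $\theta$ and all $t\le2N$. By Markov's inequality with the best choice of $\theta$,
\[
\Pr\Bigl[|x_t(S)|>\frac{\gamma}{\rho}\,d(S)\Bigr]\le2\exp\Bigl(-\frac{\gamma^2k}{4\rho^2N\tau}\Bigr)=2n^{-C/6400}.
\]
Take a union bound over $t\le2N$ and the at most $2n$ members of the family $\cR$ from Theorem~\ref{thm:racke}. By that theorem, with high probability every $x_t$ is light.

As long as the sequence is not frozen, each round shrinks $U$ by a factor $1-1/\kappa$ with conditional probability at least $1/2$. After more than $\kappa\ln n$ such successes, $U$ is empty. By a Chernoff bound, the probability of completing $N$ unfrozen rounds with fewer successes is $n^{-\Omega(C)}$. So with high probability $x_{2N}$ is a light partial solution with $U(x_{2N})=\emptyset$.
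\end{proof}

\section{Orientation algorithm}

It remains to turn the imbalances into an orientation and to handle small $k$.

\begin{lemma}\label{lem:realize}
Given a vector $x$ as in Theorem~\ref{thm:round}, an orientation of $G$ with imbalance vector $x$ can with high probability be found in time $\tO(m)$.
\end{lemma}

\begin{proof}
Since $x$ is light, the max-flow min-cut theorem gives a flow of divergence $x$ that uses at most $w(e)/40$ of each edge $e$. We may take it to be acyclic. It then carries at most $n/2$ on each edge, because the positive entries of $x$ sum to at most $n/2$. With capacities $\min\{w(e),n\}$, the optimal congestion is therefore at most $1/2$. Theorem~\ref{thm:peng} finds a flow $\varphi$ of divergence $x$ with $|\varphi(e)|\le w(e)$, where flow values are measured along a fixed reference direction of each edge.

Let $g=(w+\varphi)/2$, so that $0\le g(e)\le w(e)$. Viewed as a flow in the reference directions, $w$ has divergence congruent to $d(\{v\})\equiv x(v)\pmod2$ at each $v$. Hence $g$ has integral divergence, and Lemma~\ref{lem:flowround} rounds it to an integral flow $g'$ with $0\le g'(e)\le w(e)$. Direct $g'(e)$ copies of $e$ in the reference direction and the remaining copies against it. The imbalance vector is the divergence of $2g'-w$. This equals the divergence of $2g-w=\varphi$, which is $x$.
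\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $k\ge k_0$, apply Theorem~\ref{thm:round} and Lemma~\ref{lem:realize}. As $x$ is feasible, every shore $S$ is entered by $(d(S)-x(S))/2\ge k$ arcs.

If $k<k_0$, we reduce to a simple graph. Cap all weights at $2k$, which preserves $2k$-edge-connectivity. Replace each vertex, now of degree $D\ge2k$ say, by the $k$-th power of a cycle on $D+1$ vertices. This gadget is simple and $2k$-edge-connected. Attach each incident edge copy to its own gadget vertex. A cut of the new graph either splits a gadget or corresponds to a cut of the capped graph, so the new graph is $2k$-edge-connected. It has $O(km)$ vertices and $O(k^2m)$ edges, and Theorem~\ref{thm:bh} orients it in time $\tO(k^5m)=\tO(m)$. Contracting the gadgets preserves $k$-arc-connectivity. The copies removed by capping are directed arbitrarily.
\end{proof}

\section{Applications}\label{sec:app}

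\subsection{Nearly well-balanced orientations}

Let $\lambda(u,v)$ be the minimum weight of a cut separating $u$ and $v$. Nash-Williams \cite{NW60} also proved that every graph has a \emph{well-balanced} orientation, with $\lfloor\lambda(u,v)/2\rfloor$ arc-disjoint paths from $u$ to $v$ for all $u,v$. In highly connected graphs our orientation comes close to this for all pairs, while meeting the global requirement exactly.

\begin{corollary}
For $k\ge k_0$, the orientation in Theorem~\ref{thm:main} with high probability has the following further properties. At every vertex the in-degree and the out-degree differ by at most one. For all $u\ne v$, there are at least $\bigl(1-O(\sqrt{\log^{15}n/k})\bigr)\lambda(u,v)/2$ arc-disjoint paths from $u$ to $v$.
\end{corollary}

\begin{proof}
The imbalance vector lies in $\{-1,0,1\}^V$ and is light. So at least $(1-\gamma)d(S)/2$ arcs leave each shore $S$, and Menger's theorem gives the paths.
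\end{proof}

\subsection{Augmenting and orienting}

\begin{corollary}
Given an integer $k\ge1$ and any graph with integer weights, where $k$ and the weights are polynomially bounded, we can with high probability find in time $\tO(m+n)$ a smallest multiset of new edges whose addition permits a $k$-arc-connected orientation, together with such an orientation.
\end{corollary}

\begin{proof}
By the theorem of Nash-Williams, the new edges must form a minimum augmentation to edge connectivity $2k$. Cen, Li and Panigrahi \cite{CLP22} find one with high probability in time $\tO(m+n)$. The augmented graph thus has $\tO(m+n)$ weighted edges, and Theorem~\ref{thm:main} applies to it.
\end{proof}

\section{Discussion}

We have shown that a $k$-arc-connected orientation can be found in near-linear time for every $k$. The algorithm is Monte Carlo, and the exponent of the logarithm is large. We have made no attempt to reduce it. Our rounding does not replace the algorithm of \cite{BH09} for small $k$, because there a cut with small additive slack need not be a near-minimum cut.

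Two questions remain open. The first is whether the algorithm can be made deterministic. Besides a deterministic tree packing and thin order, this would require a way to choose the signs in Algorithm~\ref{alg:round}. The second is whether an exactly well-balanced orientation can be found in near-linear time. Its constraints involve cuts of very different weights, which a single tree packing does not capture.

\end{document}
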